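\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\E}{\mathbb E}
\newcommand{\hZ}{\widehat{\mathbb Z}}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\den}{den}

\title{Logarithmic Convergence of Polynomial Averages}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We locate the endpoint of Bourgain's polynomial ergodic theorem for
logarithmic convergence. For every integer polynomial $P$ and every
$f\in L\log\log\log L$ the means
$$\frac1{\log N}\sum_{n=1}^N\frac1n f(T^{P(n)}x)$$
converge almost everywhere, and the usual ergodic means converge
outside a set of lengths of logarithmic density zero. For the squares
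both statements fail in $L(\log\log\log L)^{\alpha}$ for every
$\alpha<1$.
\end{abstract}

\section{Introduction}

Let $P$ be a polynomial of degree $d\ge2$ with integer coefficients,
let $(X,\Sigma,\mu,T)$ be an invertible probability preserving system,
and put
$$A_Nf(x)=\frac1N\sum_{n=1}^Nf(T^{P(n)}x).$$
Bourgain \cite{Bo} proved that $A_Nf$ converges almost everywhere if
$f\in L^p$, $p>1$. Buczolich and Mauldin \cite{BM} showed that this is
false in $L^1$ for the squares, and LaVictoire \cite{La} extended their
theorem to higher powers and to the primes. See \cite{FMS} for averages
over short intervals, and \cite{BCK}, \cite{KS} for sparse sequences of
other kinds which are good for $L^1$.

The endpoint problem asks where, between $L^1$ and the spaces $L^p$,
convergence begins. For the primes Trojan \cite{Tr} proved convergence
in $L(\log L)^2\log\log L$. For polynomials we know of no published
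convergence theorem in a class larger than $L\log L$, either for $A_N$
or for its logarithmic means. We solve the problem for the following
mode of convergence. Below $\log_3$ and $\log_4$ are the third and
fourth iterates of $\max(1,\log t)$.

\begin{definition}
A sequence $(a_n)$ \emph{converges logarithmically} to $a$ if
$$\lim_{N\to\infty}\frac1{\log N}\sum_{n\le N}\frac{|a_n-a|}{n}=0.$$
\end{definition}

In particular, $a_n\to a$ outside a set of logarithmic density zero.

\begin{theorem}\label{main}
If $\int|f|\log_3|f|\,d\mu<\infty$, then there is $f^*\in L^1$ such
that $A_Nf(x)$ converges logarithmically to $f^*(x)$, and
\begin{equation}\label{logmeans}
\frac1{\log N}\sum_{n\le N}\frac1nf(T^{P(n)}x)\to f^*(x),
\end{equation}
for almost every $x$. Moreover, $A_{N_i}f\to f^*$ almost everywhere
whenever $N_1\ge2$ and $N_{i+1}\ge N_i^{1+c}$ for some $c>0$.
\end{theorem}

\begin{theorem}\label{sharp}
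Let $P(n)=n^2$, and let $\psi\ge1$ be nondecreasing with
$\psi(t)=o(\log_3t/\log_4t)$. In every aperiodic system on a Lebesgue
space there is $f\ge0$ with $\int f\psi(f)\,d\mu<\infty$ such that
$$\limsup_{N\to\infty}\ \min_{N\le n\le N^2}A_nf=\infty$$
on a set of positive measure.
\end{theorem}

Such an $f$ violates each conclusion of Theorem \ref{main}, the last
one with $N_i=2^{2^i}$. So for the squares these conclusions hold on
$L(\log_3L)^\alpha$ if and only if $\alpha\ge1$. Two things are not
settled here. A factor $\log_4$ separates the two theorems, and we do
not prove that $A_Nf$ converges along the full sequence of lengths.

Theorem \ref{main} comes from a maximal inequality. Group the lengths
$N$ into windows $[2^{2^j},2^{2^{j+1}})$ and consider a function of
height $H$. Windows far below $H$ are harmless. Beyond $\exp(H^C)$ the
values of $P$ can be replaced by a nonnegative periodic weight. About
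$\log H$ windows lie in between, and there the common period of the
relevant frequencies is longer than the average. We show that a weak
$(1,1)$ inequality holds nevertheless, once $O(\log_3H)$ windows are
set aside.

Section \ref{nt} collects facts about exponential sums. In Section
\ref{short} we compare a sum of nonnegative functions of periods at
most $Q$ on a short interval with the same sum on all of $\Z$. This is
akin to the theorems of Bazzi \cite{Ba} and Braverman \cite{Br} on
bounded independence, but we need intervals as short as
$Q^{(\log\log Q)^C}$, and the proof is different. Section \ref{models},
the longest, approximates polynomial averages by sums of this kind.
Section \ref{trees} contains the construction behind Theorem
\ref{sharp}. It uses the thickened sets of quadratic residues of
\cite{BM}. Both theorems are deduced in Section \ref{proofs}. For a
first reading we suggest the statements of Lemmas \ref{circle},
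\ref{transfer} and \ref{model}, followed by Section \ref{proofs}.

Constants, including those in $\ll$, may depend on $P$. Replacing $T$
by $T^{-1}$ if necessary, we assume that the leading coefficient $b$
of $P$ is positive. On $\Z$ we take $Ty=y+1$. We write
$e(t)=e^{2\pi it}$, and $\E_I$ is the average over a finite set $I$.
Periodic functions on $\Z$ are also regarded as functions on
$\hZ=\prod_p\Z_p$, and $\E$ is the Haar integral, that is, the mean
value. The characters of $\hZ$ are $e(\theta y)$, $\theta\in\Q/\Z$, and
$\den\theta$ is the reduced denominator of $\theta$.

\section{Number theory/Exponential sums}\label{nt}

We use the large sieve \cite[Chapter 7]{IK} in the following form. If
$\theta$ runs over distinct fractions with $\den\theta\le Q$, and $I$ is
an interval with $|I|\ge Q^2$, then
\begin{equation}\label{ls}
\E_I\Big|\sum_\theta c_\theta e(\theta y)\Big|^2\le2\sum_\theta|c_\theta|^2,
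\qquad
\sum_\theta|\E_I\,g(y)e(-\theta y)|^2\le2\E_I|g|^2.
\end{equation}
Put $G(\theta)=\E\,e(\theta P(n))$. The bounds of Hua and Weil give
\begin{equation}\label{hua}
|G(\theta)|\ll(\den\theta)^{-1/(2d)},\qquad
|G(\theta)|\ll p^{-1/2}\ \text{ if $\den\theta=p$ is prime.}
\end{equation}
For a finite set $\Theta\subset\Q/\Z$ define
$$w_\Theta(h)=\sum_{\theta\in\Theta}G(\theta)e(-\theta h),\qquad
U_{\Theta,L}f(y)=\frac1L\sum_{0\le h<L}w_\Theta(h)f(y+h).$$
If $\Theta=q^{-1}\Z/\Z$, then $w_\Theta(h)$ equals
$w_q(h)=\#\{n\bmod q:P(n)\equiv h\}$, which is nonnegative and has mean
one.

\begin{lemma}\label{circle}
There is $c_0>0$ with the following property. Suppose that $\Theta$
contains all fractions of denominator at most $R$, and only fractions
of denominator at most the integer $L$. If $N^{c_0}\ge L$, then $A_N$
differs from a convex combination of the operators $U_{\Theta,mL}$,
$m\ge1$, by a convolution whose multiplier is $O(R^{-1/(2d)})$.
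\end{lemma}

\begin{proof}
Let $m_N(\xi)=N^{-1}\sum_{n\le N}e(\xi P(n))$ and
$v(\beta)=\int_0^1e(\beta bN^ds^d)\,ds$, so that
$|v(\beta)|\ll(1+N^d|\beta|)^{-1/d}$. We recall the standard description
of $m_N$ (see \cite{Bo}, \cite{Va}). There are $c_1,c_2>0$ such that
$$m_N(\theta+\beta)=G(\theta)v(\beta)+O(N^{-1/2})\quad\text{if }
\den\theta\le N^{c_1},\ |\beta|\le N^{c_1-d},$$
these arcs are disjoint for large $N$, and $|m_N|\ll N^{-c_2}$ outside
them.

If $s$ is uniform in $[0,1]$, then $bN^ds^d$ has a nonincreasing
density. Its law is therefore a mixture of uniform laws on intervals
$[0,\ell]$, and $\ell<N$ has probability at most $N^{-1/2}$. Round $\ell$
up to a multiple $\ell'$ of $L$. If $\ell\ge N$ and $|\beta|\le1/2$, then
$$\frac1{\ell'}\sum_{0\le h<\ell'}e(\beta h)
=\frac1\ell\int_0^\ell e(\beta t)\,dt+O(N^{-1/2}).$$
For $|\beta|\le N^{-1/2}$ this follows by comparing the sum with the
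integral, and for larger $|\beta|$ both are $O(N^{-1/2})$. Hence the
corresponding mixture of the $U_{\Theta,\ell'}$ has multiplier
$\sum_{\theta\in\Theta}G(\theta)v(\xi-\theta)+O(N^{2c_0-1/2})$, with
$\xi-\theta$ reduced to $[-1/2,1/2]$. The $\theta$ whose arcs do not
contain $\xi$ contribute $O(N^{2c_0-c_1/d})$. If $\xi$ lies in the arc of
some $\theta\notin\Theta$, then $|G(\theta)|\ll R^{-1/(2d)}$. Since
$R\ll N^{c_0}$, the lemma holds for small $c_0$.
\end{proof}

We also need exponential sums conditioned on a residue class. Given $q$
and $0\le t<q$ with $w_q(t)>0$, put
$$G_t(\xi)=\E\big(e(\xi(P(n)-t)/q)\ \big|\ P(n)\equiv t\bmod q\big).$$
Let $\pi(p,m)=\min(p^{-1},p^{-m/(3d)})$.

\begin{lemma}\label{cond}
For each $q$ there is a multiplicative function $0\le\Gamma\le1$ with
$$\sum_t\frac{w_q(t)}q|G_t(\xi)|^2\le\Gamma(\den\xi)$$
which satisfies, uniformly in $q$,
\begin{align*}
\Gamma(p)&\ll p^{-1},\qquad \Gamma(p^k)\ll\pi(p,k)^2\quad(k\ge2)
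&&\text{if }p\nmid q,\\
\Gamma(p^k)&\ll\pi(p,k+v)\quad(k\ge1)&&\text{if }p^v\,\|\,q,\ v\ge1.
\end{align*}
\end{lemma}

\begin{proof}
By the Chinese remainder theorem the left side is a product of local
factors, each at most one. Suppose that $p^k\|\den\xi$ and $p^v\|q$, where
$k\ge1$, $v\ge0$. The local character then has conductor $p^m$, $m=k+v$.
If $m=1$ we use Weil's bound.

Let $m\ge2$, and suppose that $p^i\|P'(n)$ with $i<\lfloor m/2\rfloor$.
By Hensel's lemma $P$ maps the uniform measure on $n+p^{i+1}\Z_p$ to the
uniform measure on $P(n)+p^{2i+1}\Z_p$. The latter is invariant under
adding $p^{m-1}$. This shift preserves the class modulo $p^v$ and
multiplies the character by a root of unity other than $1$. So these
$n$ contribute nothing to $G_t$. The mean of the local $|G_t|$ is
therefore at most the measure of
$\{n:p^{\lfloor m/2\rfloor}\mid P'(n)\}$. This measure is $O(1/p)$, and
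factoring $P'$ over $\overline{\Q}_p$ shows that it is also
$O(p^{-\lfloor m/2\rfloor/d})$. For $v\ge1$ we finish with
$|G_t|^2\le|G_t|$. For $v=0$ there is only one class, and we square the
bound.
\end{proof}

\section{Periodic sums on short intervals}\label{short}

\begin{definition}
A \emph{$Q$-sum} is a finite sum $Z=\sum_\tau c_\tau\one_\tau$, where
$c_\tau\ge0$ and each $\tau$ is a residue class of modulus at most $Q$.
\end{definition}

\begin{lemma}\label{transfer}
Let $J\ge2$ and $Q\ge100$. Let $Z_1,\dots,Z_J$ be $Q$-sums, and put
$S=1+\sum_j\E Z_j$. If $I$ is an interval with
$\log|I|\ge CJ^{10}\log Q\log\log Q$, where $C$ is a large absolute
constant, then
$$\E_I\one_{\{\max_jZ_j>4\}}\ll\E\one_{\{\max_jZ_j>1\}}+SJ^{-2}.$$
\end{lemma}

The proof needs a frequency cutoff which behaves well on every class of
modulus at most $Q$. Put $w=\log Q$, $\eps=J^{-10}$, $n=\lceil2w\rceil$
and
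$$k=\sum_{i=1}^{n+1}\frac{4w}{\eps i},\qquad\text{so that}\qquad
\frac w\eps\le k\ll\frac{w\log w}\eps .$$
We may assume that $|I|\ge e^{10k}$. As in \cite[Section 1.3]{Ho}, let
$\chi_K$ be the convolution of $\one_{(-\infty,K]}$ with the uniform
densities on $[0,4w/(\eps i)]$, $1\le i\le n+1$. Then $0\le\chi_K\le1$,
$\chi_K=1$ up to $K$, $\chi_K=0$ from $K+k$ on, and
\begin{equation}\label{der}
\|\chi_K^{(r)}\|_\infty\le r!\Big(\frac\eps{2w}\Big)^r\qquad(r\le n).
\end{equation}

Let $D_q$ be the Fourier multiplier on $\hZ$ with symbol
$\log\den(q\theta)$, and let $D=D_1$. Functions of $D_q$ commute with
multiplication by $\one_\tau$ for every class $\tau$ modulo $q$. Write
$\|\cdot\|_\tau$ for the $L^2$ norm with respect to the uniform
probability on $\tau$. For a finite measure $h$ on $\hZ$ put
$$\|h\|_{(q)}=\max_{\tau\bmod q}\|\one_{[0,4k]}(D_q)h\|_\tau .$$
This seminorm is translation invariant, and
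$\|F\|_{(q)}\le\|F\|_\infty$ for a function $F$. Finally, for $s\ge0$ let
$E_{p,s}$ be the average over translations by
$p^{\lfloor s/\log p\rfloor}\Z_p$. It keeps the frequencies for which the
$p$-part of $\den\theta$ is at most $e^s$.

\begin{lemma}\label{cutoff}
If $q\le Q$, $\tau$ is a class modulo $q$, and $K\in\{k,3k\}$, then
$$\|\chi_K(D)h-\chi_K(D_q)h\|_\tau\le2\eps\|h\|_{(q)}.$$
\end{lemma}

\begin{proof}
Let $a_p$ and $\ell_p$ be the logarithms of the $p$-parts of $q$ and of
$\den\theta$. Then
$$\log\den\theta=\log\den(q\theta)+\sum_{p\mid q}\min(\ell_p,a_p).$$
Applying the fundamental theorem of calculus once for each $p\mid q$
gives
$$\chi_K(D)=\sum_{\mathcal P}\int
\chi_K^{(|\mathcal P|)}\Big(D_q+\sum_{p\in\mathcal P}s_p\Big)
\prod_{p\in\mathcal P}(1-E_{p,s_p})\,ds .$$
Here $\mathcal P$ runs over sets of primes dividing $q$, and
$0\le s_p<a_p$. The empty set gives $\chi_K(D_q)$. If $|\mathcal P|=r$,
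the integrand applied to $h$ has $\|\cdot\|_\tau$ norm at most
$2^r\|\chi_K^{(r)}\|_\infty\|h\|_{(q)}$. The domains with
$|\mathcal P|=r$ have total volume at most $w^r/r!$, and only $r\le n$
occurs. Now sum over $r\ge1$ using \eqref{der}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{transfer}]
Write $Y=1+\sum_jZ_j=\sum_\tau c_\tau\one_\tau$, so that $\E Y=S$. Let
$\varphi$ equal $1$ on $[0,1]$, equal $0$ on $[2,\infty)$, and be linear
in between. For $1\le j\le J$ and $0\le m\le J$ put
$$F_{j,m}=\varphi(\max_iZ_i)(Z_j/2)^m,\qquad u_{j,m}=\chi_k(D)F_{j,m}.$$
Note that $0\le F_{j,m}\le1$. We first prove that
\begin{equation}\label{approx}
\E\big(Y|u_{j,m}-F_{j,m}|^2\big)\ll J^{-8}S.
\end{equation}

Let $F=F_{j,m}$. If $\tau$ has modulus $q$, then in the notation above
$D_q=\sum_p\int_{a_p}^\infty(1-E_{p,s})\,ds$, and the projections in this
formula commute with $\one_\tau$. Lemma \ref{cutoff} and the inequality
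$(1-\chi_k(t))^2\le t/k$ give
$$\|\chi_k(D)F-F\|_\tau^2\ll\eps^2+
\frac1k\sum_p\int_{a_p}^\infty\|(1-E_{p,s})F\|_\tau^2\,ds .$$
Let $Y_{p,s}$ be the sum of those terms of $Y$ for which $a_p\le s$.
Multiplying by $c_\tau\E\one_\tau$ and summing, we bound the left side of
\eqref{approx} by a constant times
$$\eps^2S+\frac1k\sum_p\int_0^\infty
\E\big(Y_{p,s}|(1-E_{p,s})F|^2\big)\,ds .$$
Define $F'$ like $F$, keeping in each $Z_i$ only the terms with
$a_p\le s$. Both $F'$ and $Y_{p,s}$ are fixed by $E_{p,s}$, so the
integrand is at most $\E(Y_{p,s}|F-F'|^2)$. Where $Y_{p,s}>1+2J$ we have
$F=F'=0$. Everywhere $|F-F'|\le\min(1,(J+1)(Y-Y_{p,s}))$. Thus the
integrand is $O(J^2\E(Y-Y_{p,s}))$. A term of modulus $q$ occurs in
$Y-Y_{p,s}$ for a set of pairs $(p,s)$ of total length $\log q\le w$.
We obtain the bound $O(\eps^2S+J^2wS/k)$, which proves \eqref{approx}.

Next consider the trigonometric polynomial
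\begin{align*}
r_{j,m}&=\tfrac12Z_ju_{j,m}-u_{j,m+1}\\
&=\tfrac12Z_j(u_{j,m}-F_{j,m})-(u_{j,m+1}-F_{j,m+1})\qquad(m<J).
\end{align*}
Its denominators are at most $e^{3k}$. Let $h$ be the measure with mass
$|I|^{-1}\operatorname{sgn}r_{j,m}(y)$ at each $y\in I$. Applying
\eqref{ls} on each progression $I\cap\tau$ shows that $\|h\|_{(q)}\ll1$
for $q\le Q$. By Lemma \ref{cutoff}, $\|\chi_{3k}(D)h\|_\tau\ll1$ for every
term of $Y$, and so $\E(Y|\chi_{3k}(D)h|^2)\ll S$. Cauchy--Schwarz and
\eqref{approx} now give
\begin{equation}\label{rem}
\E_I|r_{j,m}|=\E\big(r_{j,m}\,\chi_{3k}(D)h\big)\ll J^{-4}S.
\end{equation}

The function $u=u_{j,0}$ does not depend on $j$. Where $Z_j>4$ we have
$|u_{j,m}|\le(|u_{j,m+1}|+|r_{j,m}|)/2$, and hence
$$|u|\le2^{-J}|u_{j,J}|+\sum_{m<J}|r_{j,m}|.$$
By \eqref{ls}, $\E_I|u_{j,J}|\ll1$. Summing over $j$ and using
\eqref{rem}, we find that
$\E_I(|u|\one_{\{\max Z_j>4\}})\ll SJ^{-2}$. Again by \eqref{ls},
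$$\E_I(1-u)^2\le2\E(1-F_{j,0})^2\le2\E\one_{\{\max Z_j>1\}}.$$
Since $1\le2|u|+4(1-u)^2$, the lemma follows.
\end{proof}

\section{Positive models}\label{models}

In this section $H$ is large and $J$ is an integer with
\begin{equation}\label{range}
\log\log H\le J\le(\log H)^2.
\end{equation}
Put $\eta=J^{-2}$ and $z=J^a\log H$, where the constant $a\ge6$ will be
chosen in Section \ref{small}. Let $W$ be the product, over primes
$p\le z$, of the least power of $p$ which is at least $z^{6d}$. Set
$$Q=\lceil WH^{4/\eta}\rceil,\qquad R=Q^{4d},\qquad
L=\lceil\exp(J^{12}z)\rceil .$$
Then $\log R\ll z$ and $\log\log L\ll J$. Let $\Theta$ be the set of
fractions of denominator at most $R$. For an interval $I$ of length $L$
put
$$g_I(y)=\E_{x\in I}\,w_\Theta(x-y)f(x).$$

\begin{lemma}\label{model}
If $0\le f\le H$, then there is a $Q$-sum $Z_I$ with $\E Z_I\le\E_If$
such that, for every interval $I'$ of length $L$,
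$$\E_{I'}|g_I-Z_I|\ll J^{-2}(1+\E_If).$$
\end{lemma}

We cut $f$ into pieces, each living on a residue class and not
concentrated on any subclass. This is a density restoring partition, as
in \cite{GPW}. We then show that $P$ cannot distinguish a piece from the
uniform measure on its class. This step is related to the level-$d$
inequalities of \cite{KLM} and \cite{GS}. We argue directly because our
intervals are short.

\subsection{Cutting $f$ into pieces}

Start with $f'=f\one_I$, and call $\sum_{x\in\tau}f'(x)$ the mass of a
class $\tau$. Suppose that some class modulo $W$ has mass at least
$H^{-2}L/W$. Among all classes of modulus $Wr$, $r\le RH^{4/\eta}$, choose
one which maximizes $r^{1-\eta}$ times its mass. Its mass is at most
$2HL/(Wr)$. So $r^\eta\le2H^3$, and its modulus $q=Wr$ satisfies
\begin{equation}\label{qsize}
q/W\le H^{4/\eta},\qquad q\le Q.
\end{equation}
Remove from $f'$ its restriction to this class, call it a piece, and
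repeat. When the process stops, $\E_If'\le H^{-2}$ and hence
$\E_If'^2\le H^{-1}$. By \eqref{ls} this remainder contributes
$O(H^{-1/2})$ to $\E_{I'}|g_I|$.

Fix a piece, living on $x_0+q\Z$. In the variable $(x-x_0)/q$ it is a
multiple of a probability measure $\nu$ on an interval $K$, with
$|K|\ge L/(2Q)$. For a class $\sigma$ modulo $r$ put
$\rho(\sigma)=r\nu(\sigma)$. The piece has mass at least $H^{-2}L/q$.
Together with maximality this gives
\begin{equation}\label{spread}
\nu(\{x\})\le H^4/|K|,\qquad\rho(\sigma)\le r^\eta\quad(r\le R).
\end{equation}
Let $\hat\nu(\xi)=\sum_x\nu(\{x\})e(-\xi x)$ and
$\mathcal E(r)=\sum_{\den\xi=r}|\hat\nu(\xi)|^2$. With $\Gamma$ from Lemma
\ref{cond} for this $q$, we will prove that
\begin{equation}\label{noise}
\sum_{1<r\le R}\Gamma(r)\mathcal E(r)\ll J^{-4}.
\end{equation}

\subsection{One prime at a time}

Let $\sigma$ be a class modulo $r$ with $\nu(\sigma)>0$, and let
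$p\nmid r$. Denote by $\rho_{\sigma,p}$ the density of
$\nu(\cdot\,|\,\sigma)$ modulo $p$, normalized to have mean one. By
Parseval's identity and \eqref{spread}, for moduli up to $R$,
\begin{equation}\label{pars}
\mathcal E(r)\le r^\eta,\qquad
\mathcal E(rp)\le\E_{\sigma\bmod r}\,\rho(\sigma)^2\,\E(\rho_{\sigma,p}-1)^2.
\end{equation}
When the second bound is used in \eqref{noise}, the classes with
$\rho(\sigma)<R^{-2}$ contribute at most $R^{-2}$ altogether, and we
discard them. Call a class of modulus at most $R$ \emph{admissible} if
$\rho(\sigma)\ge R^{-3}$. The remaining classes, and all classes
containing them, are admissible.

Put
$$\Delta(\sigma,p)=\E\frac{(\rho_{\sigma,p}-1)^2}{\max(1,\rho_{\sigma,p})}.$$
Sums over $p$ will omit the primes dividing the modulus of $\sigma$. We
claim that if $\sigma$ is admissible, $m$ is even and
$(2t)^{2m}\le L^{1/2}$, then
\begin{equation}\label{one}
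V:=\sum_{p\le t}\Delta(\sigma,p)\ll m\big(H^5/\rho(\sigma)\big)^{2/m}.
\end{equation}
Indeed, let $g_p=(\rho_{\sigma,p}-1)/\max(1,\rho_{\sigma,p})$ and
$g=\sum_{p\le t}(g_p-\E g_p)$. Then $|g_p|\le1$, $\sum_p\E g_p^2\le V$,
and $g$ has mean $V$ with respect to $\nu(\cdot\,|\,\sigma)$. This measure
has density at most $H^5/\rho(\sigma)$ on the progression $K\cap\sigma$,
which has more than $L^{1/2}$ terms. Expanding the power gives
$\E_{K\cap\sigma}\,g^m\le\E g^m+2$. On $\hZ$ the $g_p$ are independent, so
Bernstein's inequality gives $(\E g^m)^{1/m}\ll\sqrt{mV}+m$. By
H\"older's inequality
$$V\ll\big(H^5/\rho(\sigma)\big)^{1/m}\big(\sqrt{mV}+m\big),$$
and \eqref{one} follows.

Let $t_0=e^{1/\eta}$. Choosing $m\asymp\log(H^5/\rho(\sigma))$ in the first
case below, and the least even $m\ge32\log R/\log t$ in the second, we get
\begin{align}
\sum_{p\le t_0}\Delta(\sigma,p)&\ll\log(H^5/\rho(\sigma)),\label{lo}\\
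\sum_{p\le t}\Delta(\sigma,p)&\ll t^{1/4}\log R\qquad(t_0\le t\le R).\label{hi}
\end{align}

\subsection{Moduli without large ordinary factors}\label{small}

Call a prime power \emph{ordinary} if it is a prime not dividing $q$,
and \emph{exceptional} otherwise. Ordinary primes exceed $z$. By the
factors of $r$ we mean the prime powers $p^k\|r$.

We have $z^\eta\ll1$. By Lemma \ref{cond}, the sum of
$\Gamma(p^k)p^{k\eta}$ over the exceptional powers of $p$ is $O(z^{-2})$
if $p\le z$. If $p>z$, it is $O(p^{3d\eta-1})$ when $p\mid q$ and
$O(p^{3d\eta-2})$ when $p\nmid q$. By \eqref{qsize}, $q$ has
$O(J^2\log H)$ prime divisors above $z$. Therefore
\begin{equation}\label{exc}
\sum_{p^k\text{ exceptional}}\Gamma(p^k)p^{k\eta}\ll
\frac{J^2\log H}z=J^{2-a}.
\end{equation}
By the first bound in \eqref{pars}, the $r>1$ having only exceptional
factors contribute $O(J^{2-a})$ to \eqref{noise}.

Let $\mathcal R$ be the set of $r\le R$ with no ordinary factor above
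$t_0$. By \eqref{exc} and Mertens' estimate,
\begin{equation}\label{euler}
\sum_{r\in\mathcal R}\Gamma(r)r^\eta\ll
\prod_{p\le t_0}(1+O(1/p))\ll J^{C_1},
\end{equation}
where $C_1$ does not depend on $a$. Consider moduli $rp\in\mathcal R$ with
an ordinary factor $p$. By \eqref{spread},
$\rho(\sigma)\max(1,\rho_{\sigma,p})\le er^\eta$. So by \eqref{pars} and
\eqref{lo} they contribute at most a constant times
$$\frac1z\sum_{r\in\mathcal R}\Gamma(r)r^\eta\,
\E_{\sigma\bmod r}\,\rho(\sigma)\log\frac{H^5}{\rho(\sigma)}
\ll\frac{J^{C_1}\log H}z=J^{C_1-a}.$$
We now fix $a=C_1+6$. Both contributions are then $O(J^{-4})$.

\subsection{Moduli with large ordinary factors}

Here the loss $p^\eta$ in \eqref{spread} is too large, so we use only a
fractional power of that inequality. For $p>t_0$ put
$$s(p)=\frac1{\eta\log p}<1,\qquad
\Delta^*(\sigma,p)=\frac1p\,
\E\frac{(\rho_{\sigma,p}-1)^2}{\max(1,\rho_{\sigma,p})^{s(p)}}.$$
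Separating the cases $\rho_{\sigma,p}\le\sqrt p$ and
$\rho_{\sigma,p}>\sqrt p$ gives
$$\Delta^*(\sigma,p)\le p^{-1/2}\Delta(\sigma,p)
+e^{-1/(2\eta)}p^{-1}\E\rho_{\sigma,p}^2 .$$
The quantity $p^{-1}\E\rho_{\sigma,p}^2$ is the probability that
$p\mid x-x'$, where $x,x'$ are independent with law
$\nu(\cdot\,|\,\sigma)$. If $\sigma$ is admissible, then $x=x'$ has
probability at most $1/R$. Otherwise $x-x'$ has $O(\log L)$ prime
divisors. Using \eqref{hi} on dyadic ranges for the first term, we obtain
\begin{equation}\label{star}
\sum_{t_0<p\le R}\Delta^*(\sigma,p)\le\zeta:=e^{-J^2/5}
\end{equation}
for all admissible $\sigma$, since $\log L\le e^{O(J)}$.

Each remaining modulus is $r_0p_1\cdots p_l$ with $r_0\in\mathcal R$,
$l\ge1$, and ordinary factors $t_0<p_1<\dots<p_l$. Consider nested classes
$\sigma_i$ modulo $r_0p_1\cdots p_i$, and put
$\rho_i=\rho(\sigma_i)/\rho(\sigma_{i-1})$, a value of
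$\rho_{\sigma_{i-1},p_i}$. Let $s_i=s(p_i)$, $s_0=1$ and $s_{l+1}=0$. By
\eqref{spread},
$$\rho(\sigma_0)\rho_1\cdots\rho_i\le(r_0p_1\cdots p_i)^\eta
\qquad(0\le i\le l),$$
and this stays true with $\max(1,\rho_l)$ in place of $\rho_l$. Raise the
$i$th inequality to the power $s_i-s_{i+1}\ge0$ and multiply. Since
$p_i^{\eta s_i}=e$, the result implies
$$\rho(\sigma_{l-1})^2(\rho_l-1)^2\le r_0^\eta e^l\rho(\sigma_0)
\prod_{i=1}^{l-1}\rho_i^{2-s_i}\cdot
\frac{(\rho_l-1)^2}{\max(1,\rho_l)^{s_l}} .$$
By \eqref{pars}, \eqref{euler} and $\Gamma(p_i)\ll1/p_i$, the remaining
moduli contribute $O(J^{C_1}\Omega(t_0))$ to \eqref{noise}, where
$$\Omega(t)=\max_{\sigma_0}\sum_{l\ge1}\ \sum_{t<p_1<\dots<p_l\le R}
\frac{C^l}{p_1\cdots p_l}\,\E\Big(\prod_{i=1}^{l-1}\rho_i^{2-s_i}\cdot
\frac{(\rho_l-1)^2}{\max(1,\rho_l)^{s_l}}\Big).$$
The maximum is over all admissible $\sigma_0$. The expectation is over
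uniformly chosen successive subclasses, and is restricted to the event
that $\sigma_1,\dots,\sigma_{l-1}$ are admissible.

Separate the first prime, and use
$x^{2-s}\le4+4(x-1)^2/\max(1,x)^s$ together with \eqref{star}. Since
$\Omega$ is nonincreasing,
$$\Omega(t)\le C\zeta+4C\zeta\,\Omega(t)
+4C\sum_{t<p\le R}\frac{\Omega(p)}p .$$
The middle term can be absorbed on the left. Downward induction over the
primes then gives
$$\Omega(t_0)\ll\zeta\prod_{p\le R}(1+8C/p)\le e^{-J^2/5+O(J)}.$$
This completes the proof of \eqref{noise}.

\subsection{Proof of Lemma \ref{model}}

A piece of total mass $mL$ on $x_0+q\Z$ contributes to $g_I(y)$ the amount
$$m\sum_{\theta\in\Theta}G(\theta)\hat\nu(q\theta)e(\theta(y-x_0)).$$
Enlarge $\Theta$ to $\{\theta:\den(q\theta)\le R\}$. By \eqref{ls},
\eqref{hua} and \eqref{spread}, the sum changes by a function whose mean
square on $I'$ is $O(R^{-1/d}qH^4)=O(Q^{-2})$. For $y=x_0-t+qy_1$ with
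$0\le t<q$, grouping the frequencies by $\xi=q\theta$ turns the enlarged
sum into
$$w_q(t)\sum_{\den\xi\le R}G_t(\xi)\hat\nu(\xi)e(\xi y_1).$$
The term $\xi=0$ is $w_q(x_0-y)$, a $Q$-sum of mean one. By \eqref{ls} in
the variable $y_1$, the mean modulus on $I'$ of the rest is at most a
constant times
$$\sum_t\frac{w_q(t)}q
\Big(\sum_{1<\den\xi\le R}|G_t(\xi)\hat\nu(\xi)|^2\Big)^{1/2}.$$
This is $O(J^{-2})$ by Cauchy--Schwarz, Lemma \ref{cond} and
\eqref{noise}. Let $Z_I(y)$ be the sum of $mw_q(x_0-y)$ over the pieces.
The numbers $m$ add up to at most $\E_If$, so the lemma is proved.\qed

\section{Marked trees}\label{trees}

In this section $P(n)=n^2$, and $c$ denotes positive absolute constants.

\begin{lemma}\label{example}
For every large $M$ there is a periodic $f\ge0$ on $\Z$ with $\E f\ll1$
and $\log_3\max f\ll M\log M$, such that
$$\max_{N\le N_0}\ \min_{N\le n\le N^2}A_nf\ge cM$$
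on a set of density at least $c$, for some $N_0$.
\end{lemma}

\begin{proof}
Let $\gamma$ be the power of $2$ in $(1/(2M),1/M]$, and let $B=M^2$.
Consider the words of lengths $1,\dots,M$ in the letters $1,\dots,B$.
Order them lexicographically, each word before its extensions, and
identify them with $1,\dots,\omega$. Thus $B^M\le\omega\le B^{M+1}$.

Set $\kappa_1=\omega$. Given $\kappa_i$, let $q_i$ be a product of
$\kappa_i$ distinct primes from $(\kappa_i^2,2\kappa_i^2]$, put
$Q_i=q_1\cdots q_i$, and let $\kappa_{i+1}$ be the least integer with
$2^{\kappa_{i+1}}\ge Q_i^5$. Then
$2\kappa_i\le\kappa_{i+1}\ll\kappa_i\log\kappa_i$. So the $q_i$ are
pairwise coprime, $\log\kappa_\omega\ll\omega\log\omega$, and
$\log_3Q_\omega\ll M\log M$.

Following \cite{BM}, put $\Xi_i=[0,\gamma2^{\kappa_i})+q_i\Z$ and
$$F_i=q_i2^{-\kappa_i}\one_{\Xi_i},\qquad
\Lambda_i=\{y:y+n^2\in\Xi_i\text{ for some $n$ prime to }q_i\}.$$
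Then $\E F_i=\gamma$. A unit square has $2^{\kappa_i}$ square roots, so
\begin{equation}\label{seen}
\E_nF_i(y+n^2)\ge\one_{\Lambda_i}(y).
\end{equation}
The unit squares have density between $2^{-\kappa_i}(1-\gamma)$ and
$2^{-\kappa_i}$. They meet their translate by $h$ in density at most
$4^{-\kappa_i}$ times the number of divisors of $(h,q_i)$. That number
has average at most $2$ over $1\le h\le\gamma2^{\kappa_i}$. By
Bonferroni's inequality,
$$\gamma(1-3\gamma)\le\E\one_{\Lambda_i}\le\gamma .$$

Call $y$ \emph{regular} if for all $i$
\begin{enumerate}
\item[(a)] $\E_n\one_{\Lambda_i}(y+n^2)\le\gamma+\gamma^2$;
\item[(b)] if $i>1$ and $y\notin\Lambda_i$, then $[y,y+Q_{i-1}^4]$ misses
$\Lambda_i$.
\end{enumerate}
The nontrivial Gauss sums modulo $q_i$ satisfy $|G|^2\le\kappa_i^{-2}$, so
by Chebyshev's inequality (a) fails with density at most
$\gamma^{-4}\omega^{-2}$. The left endpoints of the intervals forming
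$\Lambda_i$ have density at most $2^{-\kappa_i}$, so (b) fails with
density at most $1/Q_{i-1}$. Hence the regular points have density
$1-o(1)$ as $M\to\infty$.

For a leaf $\tau$, that is, a word of length $M$, let $\mathcal A(\tau)$
be the set of its $M$ prefixes. Let $\mathcal B(\tau)$ consist of the words
obtained from these by increasing the last letter. Define
$$f=\sum_\tau\ \prod_{i\in\mathcal A(\tau)}F_i
\prod_{i\in\mathcal B(\tau)}(1-\one_{\Lambda_i}).$$
Then $f\le\omega Q_\omega$, and by independence
$$\E f\le\Big(\sum_{s\ge0}\gamma(1-\gamma+3\gamma^2)^s\Big)^M
=(1-3\gamma)^{-M}\ll1.$$

Given $y$, mark the words $i$ with $y\in\Lambda_i$. The marks are
independent. Starting from the empty word, pass repeatedly to the last
marked child. With probability $1-o(1)$ this leads to a leaf $\lambda$ all
of whose letters exceed $M$. No word in $\mathcal B(\lambda)$ is marked.

Let $y$ be regular, $Q_\lambda\le N\le Q_\lambda^2$ and $\tau<\lambda$. The
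members of $\mathcal B(\tau)$ which come after $\lambda$ belong to
$\mathcal B(\lambda)$. By (b), their factors equal $1$ at $y+n^2$ for all
$n\le N$. The product of the other factors has period $Q_\lambda$, so its
average over $n\le N$ is at least half its complete average. Put
$\beta=1-\gamma-\gamma^2$. By \eqref{seen}, (a) and the Chinese remainder
theorem,
\begin{equation}\label{levels}
A_Nf(y)\ge\frac12\sum_{m=1}^M\ \sum_{s<\lambda_m}
\one_{\{\lambda_1\dots\lambda_{m-1}s\text{ marked}\}}\,
\beta^{\lambda_m-s}\,V_{\lambda_1\dots\lambda_{m-1}s}.
\end{equation}
Here $m$ is the first place where $\tau$ and $\lambda$ differ, and $V$ is
the Mandelbrot cascade defined by $V=1$ at the leaves and
$$V_\alpha=\sum_{s=1}^B\one_{\{\alpha s\text{ marked}\}}\,
\beta^{B-s}V_{\alpha s}.$$
Induction from the leaves gives $1\ge\E V_\alpha\ge(1-O(1/M))^M\ge c$.
Also $\E V_\alpha^2\le1+\frac23\max_s\E V_{\alpha s}^2$, because
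$\gamma/(1-\beta^2)\le2/3$, and so $\E V_\alpha^2\le3$. By the
Paley--Zygmund inequality $V_\alpha\ge c$ with probability at least $c$.

Conditioning on $\lambda$ involves only the marks in
$\mathcal A(\lambda)\cup\mathcal B(\lambda)$, and none of these occurs in
\eqref{levels}. For each $m$, with conditional probability at least $c$
some $s\in[\lambda_m-M,\lambda_m)$ gives a marked word and the last such
word has $V\ge c$. The $m$th term of \eqref{levels} is then at least $c$.
The number of these $m$ is at most $M$ and has mean at least $cM$.
Therefore the right side of \eqref{levels} is at least $cM$ with
probability at least $c$. Take $N_0=Q_\omega$.
\end{proof}

\section{Proofs of the Main Results}\label{proofs}

\begin{lemma}\label{middle}
Let $H$ be large and assume \eqref{range}. Let $B_1,\dots,B_J$ be finite
convex combinations of operators $A_N$ with $\log N\ge J^{a+13}\log H$.
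Then for every finitely supported $f:\Z\to[0,H]$,
$$\#\{\max_jB_jf>C\}\le\|f\|_1 .$$
\end{lemma}

\begin{proof}
We use the notation of Section \ref{models}. First let $0\le f\le H$ be
periodic with $\E f\le1$. Put $I_i=[iL,(i+1)L)$. The functions $g_{I_i}$
depend periodically on $i$, and we choose the $Z_{I_i}$ of Lemma
\ref{model} periodically too.

By Lemma \ref{circle}, $B_jf$ differs from a convex combination of the
functions $U_{\Theta,mL^2}f$ by an error of mean modulus $O(1/H)$. For
$y\in I_i$, the number $U_{\Theta,mL^2}f(y)$ is within $2R^2H/L$ of the
average of $g_{I_{i'}}(y)$ over $i\le i'<i+mL$. Replace each $g_{I_{i'}}$
by $Z_{I_{i'}}$. We obtain
$$B_jf(y)=Z_{i,j}(y)+\mathrm{err}_j(y)\quad(y\in I_i),\qquad
\E|\mathrm{err}_j|\ll J^{-2},$$
where $Z_{i,j}$ is a convex combination, with coefficients independent of
$i$, of the averages $n^{-1}(Z_{I_i}+\dots+Z_{I_{i+n-1}})$.

For each fixed $y\in\hZ$ apply the Hardy--Littlewood maximal inequality
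in the variable $i$, and then integrate in $y$. This shows that the mean
over $i$ of $\E\one_{\{\max_jZ_{i,j}>\lambda\}}$ is $O(1/\lambda)$. Lemma
\ref{transfer} applies to the $Q$-sums $Z_{i,j}/\lambda$ on $I_i$, since
$J^{10}\log Q\log\log Q\ll J^{11}z$. For $\lambda\ge1$ the mean over $i$ of
the corresponding $S$ is at most $1+J$. Therefore
$\{\max_jB_jf>4\lambda+1\}$ has density $O(1/\lambda+1/J)$. This is at most
$1/2$ for a suitable constant $\lambda$. Put $C=4\lambda+1$.

For finitely supported $f\ne0$ we use random translates, as in \cite{Sa}.
Let $E=\{\max_jB_jf>C\}$. Extend $f$ with a large period $M$, and take the
maximum of $n=\lfloor M/\|f\|_1\rfloor$ independent uniform translates.
This function is bounded by $H$ and has mean at most one. By positivity
$1-(1-\#E/M)^n\le1/2$. Letting $M\to\infty$ gives $\#E\le\|f\|_1$.
\end{proof}

Put $H_j=2^{2^j}$. From now on $B_j$ is any convex combination of the
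$A_N$ with $N$ in the window $[H_j,H_{j+1})$.

\begin{theorem}\label{maximal}
There is $C$ such that for large $k$, in every system, and for
$0\le f\le H_k$,
$$\mu\Big\{\sup_{j\ge k+C\log k}B_jf>C\Big\}\le C\int f\,d\mu .$$
\end{theorem}

\begin{proof}
By Calder\'on's transference principle \cite{Ca} we may work with finitely
supported functions on $\Z$. Let $H=H_k$ and $i_0=2d\,2^k$. Lemma
\ref{middle} with $J\asymp k$ handles $k+C\log k\le j\le(a+15)k$. With
$J=2i_0$ it handles $(a+15)k<j\le2i_0$.

For the other windows put $q_i=(2^i)!$, $\Theta_i=q_i^{-1}\Z/\Z$ and
$L_i=q_i^4$. Given $j>2i_0$, let $i=\lfloor j/2\rfloor$. By Lemma
\ref{circle}, $B_jf$ is within $O(2^{-i/(2d)}\|f\|_2)$ in $\ell^2$ of a
convex combination of functions $U_{\Theta_i,L}f$ with $L_i\mid L$. Define
$$h_{i_0}=U_{\Theta_{i_0},L_{i_0}}f,\qquad
h_l=U_{\Theta_l\setminus\Theta_{l-1},L_l}f\quad(l>i_0).$$
Then $\|h_{i_0}\|_1=\|f\|_1$. Also $\|h_l\|_2\ll2^{-l/(2d)}\|f\|_2$: in the
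multiplier the nearest frequency is controlled by \eqref{hua}, and the
others contribute $O(q_l^2/L_l)$. Let $\mathcal M_l$ be the
Hardy--Littlewood maximal operator along progressions of difference
$L_l$. By periodicity of the weights,
$$|U_{\Theta_i,L}f|\le\sum_{l\ge i_0}\mathcal M_lh_l\qquad(L_i\mid L).$$
The term $l=i_0$ obeys a weak $(1,1)$ bound. The other terms and all the
errors have $\ell^2$ norms with sum $O(\|f\|_2/H)$. Since
$\|f\|_2^2\le H\|f\|_1$, Chebyshev's inequality finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We may assume that $f\ge0$. For large $k$ put
$f_k=f\one_{\{H_{k-1}<f\le H_k\}}$ and $m_k=\int f_k\,d\mu$. By hypothesis
$\sum m_k\log k<\infty$. We claim that
\begin{equation}\label{sum}
\sum_k\sup_jB_jf_k<\infty\quad\text{almost everywhere.}
\end{equation}

For $j\le k-2$ all the $B_jf_k$ vanish outside one set of measure at most
$H_{k-1}\mu\{f_k\ne0\}\le m_k$, and the Borel--Cantelli lemma applies. The
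supremum over $k-2<j<k+1+C\log(k+1)$ has integral $O(m_k\log k)$, which is
summable.

Let $h_k$ be the supremum over the remaining $j$. Theorem \ref{maximal},
applied to $f_k/t\le H_{k+1}$, gives $\mu\{h_k>Ct\}\ll m_k/t$ for
$k^{-2}\le t\le1$. As in the lemma of Stein and N.~Weiss \cite{SW}, it
follows that
$$\mu\{h_k>C\}\ll m_k,\qquad\int\min(h_k,C)\,d\mu\ll k^{-2}+m_k\log k .$$
Both bounds are summable, and \eqref{sum} is proved.

By Bourgain's theorem the averages of $f\one_{\{f\le H_K\}}$ converge
almost everywhere to some $f_K^*$. These limits increase to a function
$f^*\in L^1$. If $B_j=\sum_Nc_{j,N}A_N$, then
$$\limsup_{j\to\infty}\sum_Nc_{j,N}|A_Nf-f^*|
\le f^*-f_K^*+\sum_{k>K}\sup_jB_jf_k .$$
By \eqref{sum} the left side vanishes almost everywhere.

Take $c_{j,N}$ proportional to $1/N$. The sum of $1/N$ over the $j$th
window is comparable to $2^j$, so $A_Nf$ converges logarithmically to
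$f^*$. In particular $A_Nf\ll\sum_{N\le n\le2N}A_nf/n=o(\log N)$, and
\eqref{logmeans} follows from
$$\sum_{n\le N}\frac1nf\circ T^{P(n)}=A_Nf+\sum_{n<N}\frac{A_nf}{n+1}.$$
Finally, a sequence with $N_{i+1}\ge N_i^{1+c}$ splits into finitely many
sequences with at most one term in each window. For each of them take
every $B_j$ to be a single average.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}]
The function $f_M$ of Lemma \ref{example} satisfies
$\psi(\max f_M)=o(M)$. Given $K\ge1$, choose $M\ge K$ so large that
$g=Kf_M/M$ has $\E\,g\psi(g)\le2^{-K}$. Copy $g$ onto a Rokhlin tower
which covers at least half of $X$ and whose height is a very large
multiple of the period. We get $g_K\ge0$ on $X$ with
$\int g_K\psi(g_K)\,d\mu\le2^{-K}$, and a set $E_K$ of measure at least
$c/4$ on which
$$\sup_N\ \min_{N\le n\le N^2}A_ng_K\ge cK .$$
Let $f=\sup_Kg_K$. Almost everywhere $\sum_Kg_K<\infty$, so the supremum is
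attained and $\int f\psi(f)\,d\mu\le1$. Each $A_nf$ is finite almost
everywhere. Hence the conclusion holds at almost every point lying in
infinitely many $E_K$, and these points form a set of measure at least
$c/4$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Ba} L. Bazzi, Polylogarithmic independence can fool DNF
formulas, \emph{SIAM J. Comput.} 38 (2009), 2220--2272.
\bibitem{Bo} J. Bourgain, Pointwise ergodic theorems for arithmetic sets,
\emph{Publ. Math. IH\'ES} 69 (1989), 5--45.
\bibitem{Br} M. Braverman, Polylogarithmic independence fools $AC^0$
circuits, \emph{J. ACM} 57 (2010), Art. 28.
\bibitem{BM} Z. Buczolich and R. D. Mauldin, Divergent square averages,
\emph{Ann. of Math.} 171 (2010), 1479--1530.
\bibitem{BCK} W. Burstein, L. Catani and B. Krause, Pointwise convergence
of random ergodic averages at the $L^1$ endpoint, arXiv:2610.04106.
\bibitem{Ca} A. P. Calder\'on, Ergodic theory and translation-invariant
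operators, \emph{Proc. Nat. Acad. Sci. USA} 59 (1968), 349--353.
\bibitem{FMS} A. Fragkos, H. Mousavi and A. Stokolosa, Polynomial ergodic
averages along short intervals, arXiv:2608.24831.
\bibitem{GPW} M. G\"o\"os, T. Pitassi and T. Watson,
Query-to-communication lifting for BPP, \emph{SIAM J. Comput.} 49 (2020).
\bibitem{GS} B. Green and M. Sawhney, New bounds for the
Furstenberg--S\'ark\"ozy theorem, arXiv:2411.17448.
\bibitem{Ho} L. H\"ormander, \emph{The Analysis of Linear Partial
Differential Operators I}, Springer, 1983.
\bibitem{IK} H. Iwaniec and E. Kowalski, \emph{Analytic Number Theory},
Amer. Math. Soc., 2004.
\bibitem{KLM} N. Keller, N. Lifshitz and O. Marcus, Sharp
hypercontractivity for global functions, arXiv:2307.01356.
\bibitem{KS} B. Krause and Y.-C. Sun, Quantitative convergence for sparse
ergodic averages in $L^1$, arXiv:2504.12510.
\bibitem{La} P. LaVictoire, Universally $L^1$-bad arithmetic sequences,
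\emph{J. Anal. Math.} 113 (2011), 241--263.
\bibitem{Sa} S. Sawyer, Maximal inequalities of weak type,
\emph{Ann. of Math.} 84 (1966), 157--174.
\bibitem{SW} E. M. Stein and N. J. Weiss, On the convergence of Poisson
integrals, \emph{Trans. Amer. Math. Soc.} 140 (1969), 35--54.
\bibitem{Tr} B. Trojan, Endpoint estimates for the maximal function over
prime numbers, \emph{J. Fourier Anal. Appl.} 25 (2019).
\bibitem{Va} R. C. Vaughan, \emph{The Hardy--Littlewood Method}, 2nd ed.,
Cambridge Univ. Press, 1997.
\end{thebibliography}
\end{document}
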